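\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\newcommand{\Bf}{\mathfrak B}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\gf}{\mathfrak g}
\newcommand{\nn}{\mathbf n}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\kk}{\kappa}
\newcommand{\ep}{\varepsilon}
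\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lep}{\preccurlyeq}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\case}[1]{\medskip\noindent$\bullet$ \textbf{#1}}

\begin{document}

\title[A.s. anomalous dissipation for the cubic wave equation]
{Almost sure anomalous dissipation for the cubic wave equation with Kolmogorov--Zakharov initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the renormalised cubic wave equation on $\T^3$ with Gaussian initial data of Sobolev regularity just below $\al-\frac32$, where $\al>\frac54$. Its solution is unique and is a limit of energy conserving solutions. We prove that conservation of energy survives in this limit if and only if $\al>\frac43$. At $\al=\frac43$ the data have the Kolmogorov--Zakharov spectrum of wave turbulence. Then almost every solution loses energy to infinite frequency at an explicit constant rate, uniformly in space, in both directions of time and throughout its lifespan. For $\al<\frac43$ the rate is infinite, and we find its exact asymptotics. There is no forcing, damping, small parameter or large box limit.
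\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Wick ordered cubic nonlinear wave equation (NLW):
\begin{align}
\begin{cases}
\dt^2u+(1-\Delta)u+\wick{u^3}=0\\
(u,\dt u)|_{t=0}=(u_0^\omega,u_1^\omega)+(\phi_0,\phi_1),
\end{cases}
\quad (t,x)\in\R\times\T^3,
\label{NLW}
\end{align}
where $u$ is real-valued and $\T^3=(\R/2\pi\Z)^3$ carries the normalised Lebesgue measure. We write $\HH^\sigma=H^\sigma(\T^3)\times H^{\sigma-1}(\T^3)$. The pair $(\phi_0,\phi_1)\in\HH^{6/5}$ is arbitrary, and
\begin{align}
u_0^\omega=\sum_{n\in\Z^3}\frac{g_n(\omega)}{\jb n^{\al}}e^{in\cdot x},
\qquad
u_1^\omega=\sum_{n\in\Z^3}\frac{h_n(\omega)}{\jb n^{\al-1}}e^{in\cdot x}.
\label{data}
\end{align}
Here $\jb n=(1+|n|^2)^{1/2}$, and $g_n,h_n$ are standard complex Gaussian random variables, independent apart from the relations $g_{-n}=\overline{g_n}$ and $h_{-n}=\overline{h_n}$. Almost surely, the data \eqref{data} lie in $\HH^\sigma$ exactly when $\sigma<\al-\frac32$. Their energy is infinite for $\al\le\frac52$, and the $L^2$ norm of $u_0^\omega$ is infinite for $\al\le\frac32$.

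A basic question for Hamiltonian equations with such data is what remains of the conservation of energy. The usual substitute is the modified energy of the $I$-method \cite{CKSTT}. One applies a smoothing operator $I=I_N$, equal to the identity on frequencies $|n|\ll N$, and bounds the increments of the energy of the smoothed function by commutator estimates. Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} used this to globalise solutions of the two-dimensional stochastic cubic wave equation. Forlano \cite{F1} did so for the Benjamin--Bona--Mahony equation with Gaussian data of logarithmically divergent $L^2$ norm, and has since obtained global solutions in the whole range of the local theory \cite{F2}. The same approach was proposed for \eqref{NLW} in \cite{OPT}.

Commutator estimates give upper bounds on the flux of energy through frequency $N$. Our aim is to compute this flux as $N\to\infty$, and so to decide whether energy is in fact conserved. We work with \eqref{NLW} because it has many resonances among comparable high frequencies, and these turn out to carry energy to infinity.

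\subsection{Almost sure local well-posedness}

Let $z$ be the solution of $\dt^2z+(1-\Delta)z=0$ with data \eqref{data}. For $u=z+v$, the nonlinearity in \eqref{NLW} means
\begin{align}
\wick{u^3}=\wick{z^3}+3\wick{z^2}v+3zv^2+v^3.
\label{wickcube}
\end{align}
Burq and Tzvetkov \cite{BT} treated the cubic wave equation for $\al>\frac32$, where no renormalisation is needed. Oh, Pocovnicu and Tzvetkov \cite{OPT} proved almost sure local well-posedness of \eqref{NLW} for $\al>\frac54$. See \cite{Bring,OWZ,BDNY} for rougher problems, down to the Gibbs measure at $\al=1$. We use the result of \cite{OPT} in the following form, which we reprove since we need more information on $v$.

\begin{proposition}\label{PROP:LWP}
Let $\al>\frac54$. Almost surely, for every $(\phi_0,\phi_1)\in\HH^{6/5}$, there is a unique maximal solution $u=z+v$ of \eqref{NLW} with $v$ in the class \eqref{class}, defined on an open interval $J_{\max}\ni0$. On compact subsets of $J_{\max}$, the pair $(u,\dt u)$ is the limit in $C_t\HH^{-1/4}$, as $K\to\infty$, of the finite energy solutions of
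\begin{align}
\dt^2u^K+(1-\Delta)u^K+(u^K)^3-3\E\big[(P_{\le K}z)^2\big]u^K=0
\label{trunc}
\end{align}
with data $P_{\le K}(u_0^\omega,u_1^\omega)+(\phi_0,\phi_1)$. Here $P_{\le K}$ is a smooth dyadic frequency cutoff.
\end{proposition}

Each $u^K$ is global and conserves the Hamiltonian of \eqref{trunc}.

\subsection{Almost sure anomalous dissipation}

Fix a real radial function $m\in C_c^\infty(\R^3)$ which equals $1$ near the origin; we also write $m(r)$ for its value at $|\xi|=r$. For dyadic $N$, let $I=I_N$ be the Fourier multiplier with symbol $m(n/N)$, and let $\sigma_N=\E[(Iz)^2]$, which does not depend on $(t,x)$. The modified energy is $E_N(t)=\int_{\T^3}e_N(t)\,dx$, where
\begin{align*}
e_N=\tfrac12(\dt Iu)^2+\tfrac12|\nabla Iu|^2+\tfrac12(Iu)^2+\tfrac14(Iu)^4-\tfrac32\sigma_N(Iu)^2.
\end{align*}
Although $E_N(0)\to\infty$ for rough data, it makes sense to say that energy is conserved if $E_N(t)-E_N(0)\to0$.

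For $\frac54<\al\le\frac43$, put $\g=8-6\al\in[0,\frac12)$ and
\begin{align*}
\Phi(a)=a^{2\al-1}+(1-a)^{2\al-1},\qquad
H(a)=\begin{cases}a\log a+(1-a)\log(1-a)&\text{if }\g=0,\\
\g^{-1}\big(1-a^{1-\g}-(1-a)^{1-\g}\big)&\text{if }\g>0.\end{cases}
\end{align*}
Both functions are strictly decreasing on $(0,\frac12)$. Hence
\begin{align}
\ep_\al:=72\pi^4\int_0^{\frac12}\!\!\int_0^{\frac12}
\frac{\min(a,a')\,\big(\Phi(a)-\Phi(a')\big)\big(H(a)-H(a')\big)}{[a(1-a)a'(1-a')]^{2\al-1}}\,da\,da'
\label{eps}
\end{align}
is strictly positive. We will see that it is finite. Our main result is the following.

\begin{theorem}\label{THM:main}
Let $\al>\frac54$. Almost surely, for every $(\phi_0,\phi_1)\in\HH^{6/5}$, the following limits hold as $N\to\infty$, uniformly for $t$ in compact subsets of $J_{\max}$.
\begin{itemize}
\item[(i)] If $\al>\frac43$, then $E_N(t)-E_N(0)\to0$.
\item[(ii)] If $\al=\frac43$, then for every choice of $m$,
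\begin{align*}
E_N(t)-E_N(0)\longrightarrow-\ep_{4/3}\,|t|.
\end{align*}
\item[(iii)] If $\al<\frac43$, then $N^{-\g}(E_N(t)-E_N(0))\to-c_m\ep_\al|t|$, where $\g=8-6\al$ and $c_m=\g\int_0^\infty r^{\g-1}m(r)^2\,dr>0$.
\end{itemize}
\end{theorem}

Theorem \ref{THM:main} is an almost sure version, for a dispersive equation, of Onsager's dichotomy \cite{Ons}, with critical Sobolev exponent $-\frac16$. For the Euler equations, energy is conserved above H\"older regularity $\frac13$ \cite{Ey,CET} and need not be below it \cite{Is}. The non-conservative solutions come from convex integration and lie in classes where uniqueness fails. Here the solution is unique, it is the limit of conservative approximations, and dissipation occurs for almost every initial datum, at the critical exponent itself.

The exponent $\al=\frac43$ is the one predicted by wave turbulence theory. The wave action spectrum of \eqref{data} is $\jb n^{1-2\al}$. At $\al=\frac43$ this is $\jb n^{-5/3}$, the Kolmogorov--Zakharov (KZ) spectrum of the energy cascade for \eqref{NLW}; see \cite{ZLF,MT}. KZ spectra are defined as constant flux solutions of the wave kinetic equation, and they have been studied rigorously at that level, for instance in \cite{EV,CDG}. The kinetic equation has been derived from the cubic Schr\"odinger equation in a limit of large volume and weak nonlinearity, for rapidly decaying spectra \cite{BGHS,DH}. Flux laws for a forced and damped Schr\"odinger equation were obtained in \cite{Bed}, under hypotheses on the dissipation. We do not know of an earlier proof that a KZ spectrum produces a constant non-zero flux to infinite frequency in a Hamiltonian PDE.

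\subsection{The local energy balance}

The dissipation is spread uniformly over the torus. With $\wick{(Iu)^3}=(Iu)^3-3\sigma_NIu$, applying $I$ to \eqref{NLW} gives
\begin{align}
\dt e_N-\operatorname{div}(\dt Iu\,\nabla Iu)=-\Pi_N,
\qquad
\Pi_N:=\dt Iu\,\big(I\wick{u^3}-\wick{(Iu)^3}\big).
\label{balance}
\end{align}
The limit of $\Pi_N$ is the analogue of the Duchon--Robert defect \cite{DR}. Set
\begin{align*}
\g=\max(8-6\al,0),\qquad
\ep_*=\begin{cases}0&\text{if }\al>\frac43,\\ \ep_{4/3}&\text{if }\al=\frac43,\\ c_m\ep_\al&\text{if }\al<\frac43.\end{cases}
\end{align*}

\begin{theorem}\label{THM:local}
Let $\al>\frac54$. Almost surely, for every $(\phi_0,\phi_1)\in\HH^{6/5}$ and every trigonometric polynomial $\varphi$ on $\T^3$,
\begin{align*}
\lim_{N\to\infty}N^{-\g}\int_0^t\!\int_{\T^3}\varphi\,\Pi_N\,dx\,dt'=\ep_*\,|t|\int_{\T^3}\varphi\,dx,
\end{align*}
uniformly for $t$ in compact subsets of $J_{\max}$.
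\end{theorem}

Theorem \ref{THM:main} is the case $\varphi=1$.

Let us describe the proof. We write $u=z+Z+w$, where $Z$ is the cubic term of the Picard expansion. The flux is a quartic form in $u$. The mean of its part with three factors $z$ and one factor $Z$ converges to the collision integral of the kinetic equation. The high frequency plays the role usually played by the large box, as in the discussion of probabilistic scaling in \cite{DNY}. The main task is to show that nothing else contributes, although $w$ is neither small nor independent of $z$.

Regularity alone is not enough for this. At $\al=\frac43$ we only have $w\in H^{5/6-}$, and the direct bound for the term with three factors $z$ and one factor $w$ is $N^{1/6+}$. We show that the roughest part of $w$ at high frequency is the response of $z$ to a low frequency potential $V$. This is a paracontrolled structure in the sense of \cite{GIP,GKO,Bring}. Its contribution to the flux is the pairing of $V$ with an explicit Gaussian polynomial whose low frequencies are small. We therefore need nothing about $V$ except an $L^2$ bound, and this is why the result holds on the whole lifespan. Finally, the Gaussian Poincar\'e inequality reduces the fluctuations of the main term to the estimates already proved for the error terms. A similar use of that inequality for singular stochastic PDE appears in \cite{LOTT}.

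\begin{remark}
If the data \eqref{data} are multiplied by a constant $\lambda$, the same proof gives the rate $\lambda^6\ep_*$. At $\al=\frac43$, the spectrum is thus proportional to $(\text{flux})^{1/3}|n|^{-5/3}$, which is the KZ law, and \eqref{eps} determines its constant. By Proposition \ref{PROP:LWP}, part (ii) of Theorem \ref{THM:main} can also be read as a statement on finite energy solutions. The flux of $u^K$ through frequency $N$, integrated over $[0,t]$, tends to $\ep_{4/3}|t|$ as $K\to\infty$ and then $N\to\infty$.
\end{remark}

\begin{remark}
The equation and the law of \eqref{data} are invariant under time reversal, which is consistent with the factor $|t|$. If $\al=\frac43$ and $0<t_0\in J_{\max}$, the reversed solution $u(t_0-t)$ \emph{gains} energy at the rate $\ep_{4/3}$ for $0<t<t_0$. The sign of the flux thus comes from the independence of the initial Fourier modes, and not from the regularity class.
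\end{remark}

\begin{remark}
We do not prove that $J_{\max}=\R$. We also do not construct a stationary turbulent state: the total energy is infinite, and our results concern its increments.
\end{remark}

The paper is organised as follows. Section \ref{SEC:tools} contains the linear, counting and Gaussian estimates. In Section \ref{SEC:local} we prove Proposition \ref{PROP:LWP} and obtain the structure of $w$. In Section \ref{SEC:energy} we show that the flux is close to a deterministic function. In Section \ref{SEC:mean} we compute the limit of this function and prove Theorem \ref{THM:local}.

\section{Deterministic and probabilistic tools}\label{SEC:tools}

Throughout, we set
\begin{align*}
\be=\max\big(\tfrac32-\al,\tfrac16\big)\in\big[\tfrac16,\tfrac14\big),
\qquad\text{so that}\qquad
\jb n^{-\al}\le\jb n^{\be-\frac32},\quad\g=6\be-1.
\end{align*}
We fix $0<\kk\ll\eta\ll\frac14-\be$ and put
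\begin{align*}
s=1-\be-\eta,\qquad b=\tfrac12+\kk,\qquad b'=\tfrac12-2\kk.
\end{align*}
An exponent $a+$ stands for $a+C\eta$ with $C$ absolute. The letter $c$ denotes a small positive constant which depends only on $\be$ and may decrease from line to line. Frequency sizes are dyadic numbers $\ge1$. The $P_K$ are smooth radial Littlewood--Paley projections, $P_{\le K}=\sum_{K'\le K}P_{K'}$, and $P_{\les K}=P_{\le CK}$. We write $f_{\le M}=P_{\le M}f$ and $f_{>M}=f-f_{\le M}$. All space-time norms are taken over $J\times\T^3$, where $J\ni0$ is a deterministic compact interval on which constants may depend.

\subsection{Deterministic tools}

Let $X^{\sigma,b}$ be the space of restrictions to $J$ of functions with finite norm $\|\jb n^\sigma\jb{|\tau|-\jb n}^b\,\widetilde w(\tau,n)\|_{L^2_\tau\ell^2_n}$, where $\widetilde w$ is the space-time Fourier transform. It embeds into $C(J;H^\sigma)$ and contains the linear solutions with data in $\HH^\sigma$. Let
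\begin{align*}
\I F(t)=\int_0^t\frac{\sin((t-t')\jb\nabla)}{\jb\nabla}F(t')\,dt'.
\end{align*}
We use the standard estimates (see \cite{GTV} and \cite[Section 2.6]{Tao})
\begin{align}
\|\I F\|_{X^{\sigma,b}}+\|\dt\I F\|_{X^{\sigma-1,b}}&\les|J|^\kk\|F\|_{X^{\sigma-1,-b'}},\label{duhamel}\\
\sup_{t\in J}\Big|\int_0^t\!\int_{\T^3}Fw\,dx\,dt'\Big|&\les\|F\|_{X^{0,-b'}}\|w\|_{X^{0,b}},\label{duality}
\end{align}
whose constants are uniform for $|J|\le1$. If $\chi$ ranges over a bounded subset of $C_c^\infty(\R^3\setminus\{0\})$, Poisson summation and stationary phase give the dispersive estimate
\begin{align}
\Big|\sum_{n\in\Z^3}\chi(n/K)e^{i(n\cdot x\pm t\jb n)}\Big|\les K^3\jb{Kt}^{-1},\qquad t\in J.
\label{disp}
\end{align}
The resulting Strichartz estimates, transferred to $X^{0,b}$, include
\begin{align}
\|P_Kw\|_{L^p_{t,x}}\les K^{1-\frac2p}\|P_Kw\|_{X^{0,b}}\quad(2\le p\le4),
\qquad
\|P_Kw\|_{L^5_{t,x}}\les K^{\frac7{10}}\|P_Kw\|_{X^{0,b}}.
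\label{str}
\end{align}
By interpolation between $p=4$ and $L^2_{t,x}=X^{0,0}$, the case $p=\frac{10}3$ holds with $b$ replaced by $\frac45b<b'$. By duality,
\begin{align}
\|P_KF\|_{X^{0,-b'}}\les K^{\frac25}\|P_KF\|_{L^{10/7}_{t,x}}.
\label{dualstr}
\end{align}

We measure quadratic expressions in $z$ in the multiplier norm
\begin{align*}
\|f\|_{\M}=\sup\big\{\|fw\|_{X^{0,-b'}}:\|w\|_{X^{1/2,b}}\le1\big\}.
\end{align*}

\begin{lemma}\label{LEM:mult}
Let $f$ be a finite linear combination of functions $e^{i(n\cdot x+\theta t)}$ with $\Lambda\le\jb{|\theta|-\jb n}<2\Lambda$. Then $\|f\|_\M\les\Lambda^{-b'}\|\jb t^{-2}f\|_{L^\infty(\R\times\T^3)}$.
\end{lemma}

\begin{proof}
We may assume $\Lambda\gg1$. Choose a Schwartz function $\psi(t)$ with $\psi\ge1$ near $J$ and $\widehat\psi$ supported in $[-1,1]$. Given $\|w\|_{X^{1/2,b}}\le1$, let $W$ be an extension of $w/\psi$ to $\R$ of norm $O(1)$. As $\jb\tau\les\jb n\jb{|\tau|-\jb n}$, we have $\|W\|_{H^{1/2}(\R\times\T^3)}\les1$. Write $W=W_1+W_2$, where $W_1$ is the part with $|\tau|+|n|\le\Lambda/10$. Then $\|W_1\|_{L^2}\les1$ and $\|W_2\|_{L^2}\les\Lambda^{-1/2}$. The Fourier transform of $\psi fW_1$ is supported where $\jb{|\tau|-\jb n}\ges\Lambda$. Since $fw=\psi fW_1+\psi fW_2$ on $J$, the claim follows.
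\end{proof}

Part (i) of the next lemma is the basic counting estimate of Bringmann \cite{Bring}. We include the short proof.

\begin{lemma}\label{LEM:count}
The following bounds are uniform in $\tau\in\R$, $a,q\in\Z^3$ and the signs.
\begin{itemize}
\item[(i)] The number of $n\in\Z^3$ with $|n|\les K$ and $|\jb n\pm\jb{n+a}-\tau|\le1$ is $\les K^3/\min(K,\jb a)$.
\item[(ii)] Let $N_1\ge N_2\ge N_3\ge N_4$. The number of $(n_1,\dots,n_4)$ with $|n_j|\les N_j$, $\sum_jn_j=q$ and $|\sum_j\pm\jb{n_j}-\tau|\le1$ is $\les N_1^3N_3^2N_4^3$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $a\ne0$. The number in question is bounded by the volume of $\{\xi\in\R^3:|\xi|\les K,\ ||\xi|\pm|\xi+a|-\tau|\les1\}$. In the variables $r=|\xi|$ and $r'=|\xi+a|$, after integration over rotations about $a$,
\begin{align}
d\xi=\frac{2\pi rr'}{|a|}\,dr\,dr'\qquad\text{on }\ |r-r'|\le|a|\le r+r'.
\label{bipolar}
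\end{align}
Here $r\les K$, $r'\les\max(K,|a|)$, and $r$ determines $r'$ up to $O(1)$. This gives (i).

(ii) Fix $n_1$ and $n_4$, and put $a=n_1+n_4-q$. By (i) there are $\les N_3^2+N_3^3\jb a^{-1}$ choices of $n_3$. The sum over $n_1$ is $\les N_1^3N_3^2+N_1^2N_3^3$, and there are $\les N_4^3$ choices of $n_4$.
\end{proof}

\subsection{Probabilistic tools}

For $\nn=(n,\iota)\in\Z^3\times\{\pm1\}$, put $\theta=\iota\jb n$ and $\gf_\nn=2^{-1/2}(g_n-i\iota h_n)$. Then
\begin{align}
z(t,x)=\frac1{\sqrt2}\sum_{\nn}\frac{\gf_\nn}{\jb n^\al}e^{i(n\cdot x+\theta t)},
\qquad\overline{\gf_\nn}=\gf_{-\nn},\qquad\E[\gf_\nn\gf_{\nn'}]=\mathbf 1_{\nn'=-\nn}.
\label{z}
\end{align}
We recall some facts from Gaussian analysis; see \cite{Janson}. Wick products satisfy
\begin{align}
\E\Big|\sum a(\nn_1,\dots,\nn_k)\wick{\gf_{\nn_1}\cdots\gf_{\nn_k}}\Big|^2&\le k!\sum|a(\nn_1,\dots,\nn_k)|^2,\label{orth}\\
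\gf_{\nn_0}\wick{\gf_{\nn_1}\cdots\gf_{\nn_k}}&=\wick{\gf_{\nn_0}\cdots\gf_{\nn_k}}+\sum_{j=1}^k\mathbf 1_{\nn_j=-\nn_0}\wick{\textstyle\prod_{i\ne0,j}\gf_{\nn_i}}.\label{contr}
\end{align}
We call the terms of the last sum \emph{contractions}. On Wiener chaoses of order at most $k$, with values in a Hilbert space, all $L^p(\Omega)$ norms with $2\le p<\infty$ are equivalent. A scalar element $X$ of these chaoses satisfies the Poincar\'e inequality
\begin{align}
\E|X-\E X|^2\les\E\sup_\zeta|\partial_\zeta X|^2.
\label{poincare}
\end{align}
Here $\zeta$ runs over the real linear solutions whose data are trigonometric polynomials in the unit ball of the Cameron--Martin space $\HH^\al$, and $\partial_\zeta$ is the derivative at $\lambda=0$ under $z\mapsto z+\lambda\zeta$.

For a random variable $X$ and a number $a>0$, we write $X\lep a$ if $\|X\|_{L^p(\Omega)}\le C_pa$ for all $p<\infty$, with $C_p$ independent of the frequency sizes and translations involved.

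\begin{lemma}\label{LEM:sup}
Let $X(y)$ belong to the Hilbert space valued Wiener chaoses of order at most $6$, and be $C^1$ in a parameter $y$ ranging over a fixed compact box in $\R^d$. If $\|X(y)\|_{L^2(\Omega)}\le a$ and $\|\nabla X(y)\|_{L^2(\Omega)}\les L^Ca$ for all $y$, then $\sup_y|X(y)|\lep L^\kk a$. The same bound holds for the maximum of $O(L^C)$ such suprema.
\end{lemma}

\begin{proof}
Use $\|X\|_{L^\infty_y}\les\|X\|_{L^p_y}^{1-d/p}\|X\|_{W^{1,p}_y}^{d/p}$ with $p$ large, and the equivalence of moments. For the last claim, bound the maximum by an $\ell^p$ norm.
\end{proof}

In every application $a$ is at least a fixed negative power of $L$, and the condition on $\nabla X$ is immediate.

\subsection{Properties of the stochastic objects}

We call an operator $D$ \emph{elementary} if it is a spatial translation, possibly composed with $\jb\nabla^{-1}\dt$. The symbol $z_A$ denotes $P_ADz$, where $D$ is elementary and may change from one factor to the next. Note that $D$ multiplies the coefficients in \eqref{z} by numbers of modulus one.

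\begin{proposition}\label{PROP:sto}
Let $f=\wick{z_{A_1}\cdots z_{A_k}}$, where $k\le4$ and $A=A_1\ge\dots\ge A_k$.
\begin{itemize}
\item[(i)] $\|P_{\les K}f\|_{L^\infty_{t,x}}\lep A^\kk(A_1\cdots A_k)^\be\min(1,K/A)^{3/2}$.
\item[(ii)] If $k=2$, then $\|P_Kf\|_\M\lep A^{\be+3\kk}A_2^{\be-1/2}K/A$.
\item[(iii)] Let $k=3$ and $P_Kf\not\equiv0$. Let $L$ and $\mu$ be the largest and third largest of $A_1,A_2,A_3,K$. Then $\|P_Kf\|_{X^{0,-b'}}\lep A^{2\kk}\Bf$, where
\begin{align}
\Bf:=L^{2\be-\frac32}\mu^{2\be-\frac12}K^{\frac32-\be}\les A^\be A_2^{2\be-\frac12}K/A.
\label{B}
\end{align}
\end{itemize}
\end{proposition}

\begin{proof}
(i) Once $n_2,\dots,n_k$ are fixed, there are $\les\min(K,A)^3$ choices of $n_1$. Apply \eqref{orth} and Lemma \ref{LEM:sup}.

In (ii) and (iii) we may assume that either $K\sim A\gg A_2$ or $A\sim A_2\ges K$, since otherwise $P_Kf=0$.

(ii) Write $P_Kf=\sum_{\Lambda\les A}f_\Lambda$, with $f_\Lambda$ as in Lemma \ref{LEM:mult}. By \eqref{orth} and Lemma \ref{LEM:count}\,(ii) with $n_4=0$,
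\begin{align*}
\E|f_\Lambda(t,x)|^2\les(AA_2)^{2\be-3}A^3\min(A_2,K)^2\Lambda\les\big(A^\be A_2^{\be-\frac12}K/A\big)^2\Lambda
\end{align*}
for all $(t,x)$. Apply Lemma \ref{LEM:sup} on each unit time interval, then Lemma \ref{LEM:mult}, and use $\sum_{\Lambda\les A}\Lambda^{1/2-b'}\les A^{2\kk}$.

(iii) Let $\nu$ be the smallest of the four sizes, and let $\Theta=\theta_1+\theta_2+\theta_3\pm\jb{n_1+n_2+n_3}$. By Lemma \ref{LEM:count}\,(ii), the sum of the squared coefficients of $P_Kf$ over the indices for which $\Theta$ lies in a given unit interval is
\begin{align}
\les K^{3-2\be}(L^2\mu\nu)^{2\be-3}L^3\mu^2\nu^3\le\Bf^2.
\label{window}
\end{align}
Multiply $P_Kf$ by a smooth time cutoff and use \eqref{orth}. This bounds $\E\|P_Kf\|^2_{X^{0,-b'}}$ by the sum of the squared coefficients with the weight $\sum_\pm\jb\Theta^{-2b'}$. As $|\Theta|\les A$, this sum is $\les A^{4\kk}\Bf^2$. For the inequality in \eqref{B}, note that $\mu=A_2$ if $K\sim A\gg A_2$, and that $\mu\ges K$ if $A\sim A_2\ges K$.
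\end{proof}

Take all elementary operators to be the identity, and replace the factors $A^\kk$, $A^{2\kk}$, $A^{3\kk}$ by $A^{4\kk}$. The bounds of Proposition \ref{PROP:sto} then hold simultaneously for all dyadic sizes, with a single random constant $R=R_J$ such that $1\le R\lep1$. We sum them, using $\be<\frac14$, and obtain for all $K$ and $M$
\begin{gather}
\|z_{\le K}\|_{L^\infty_{t,x}}\les RK^{\be+5\kk},\qquad
\|\wick{z_{\le K}^2}\|_{L^\infty_{t,x}}\les RK^{2\be+5\kk},\label{R1}\\
\|P_{\les K}\wick{z_{>M}^2}\|_\M\les RK^{\be+5\kk}M^{\be-\frac12},\label{R2}\\
\big\|P_K\big(\wick{z_{>M}^3}+3\wick{z_{>M}^2z_{\le M}}\big)\big\|_{X^{0,-b'}}\les RK^{\be+5\kk}M^{2\be-\frac12}.\label{R3}
\end{gather}
We allow $M=\frac12$ here, with $z_{>1/2}=z$. The dyadic series converge absolutely in these norms. This defines $\wick{z^k}$ as the limit of $\wick{z_{\le K}^k}$ for $k=2,3$.

\section{Probabilistic local theory on $\T^3$}\label{SEC:local}

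\subsection{Controlled functions}

Let $K_0$ be a large absolute constant.

\begin{definition}\label{DEF:ctrl}
Let $k\in\{1,2\}$ and $Y\geq0$. A distribution $F$ on $J\times\T^3$ is \emph{$k$-admissible with bound $Y$} if the following hold.
\begin{itemize}
\item[(a)] For all $K$, we have $\|P_KF\|_{X^{0,-b'}}\le YK^{\be+5\kk}$.
\item[(b)] For all $K\ge K_0$ and $1\le M\le K^{3/5}$, there is a function $V$ with spatial frequencies $|n|\les M$ such that
\begin{align*}
\|V\|_{L^2_{t,x}}\le YM^{k\be+\eta},\qquad
\|P_K(F-zV)\|_{X^{0,-b'}}\le YK^{\be+2\eta}M^{k\be-\frac12}.
\end{align*}
\end{itemize}
A function $w$ is \emph{$k$-controlled with bound $Y$} if $w=\zeta+\I F$, where $F$ is as above and $\zeta$ is a linear solution whose data have norm at most $Y$ in $\HH^{6/5}$.
\end{definition}

A $1$-controlled function is also $2$-controlled. Since $\be\ge\frac16$, we have
\begin{align}
K^{-\frac15}\le M^{\be-\frac12}\qquad\text{for }1\le M\le K^{3/5}.
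\label{KM}
\end{align}
Let $w$ be $k$-controlled with bound $1$, and let $w_K=P_KDw$ with $D$ elementary. By \eqref{duhamel},
\begin{align}
\|w_K\|_{X^{0,b}}\les K^{\be-1+}.
\label{w1}
\end{align}
For $K$, $M$ and $V$ as in (b), \eqref{duhamel} and \eqref{KM} give
\begin{align}
w_K(t)=\int_0^tS(t-t')(zV)(t')\,dt'+r(t),\qquad\|r\|_{X^{0,b}}\les K^{\be-1+}M^{k\be-\frac12},
\label{w2}
\end{align}
where $r$ contains the linear solution. Here $S(t)$ is a deterministic multiplier with symbol $\sum_\pm s_\pm(n)e^{\pm it\jb n}$, and $|s_\pm(n)|\les K^{-1}\mathbf 1_{|n|\sim K}$.

\begin{proposition}\label{PROP:adm}
The distribution $\wick{z^3}$ is $2$-admissible with bound $CR$. If $\|v_j\|_{X^{s,b}}\le1$ for $j=1,2,3$, then $\wick{z^2}v_1$, $zv_1v_2$ and $v_1v_2v_3$ are $1$-admissible with bound $CR$.
\end{proposition}

\begin{proof}
In checking (b), we use that $P_K$ annihilates functions with frequencies $\les M$.

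\case{The term $\wick{z^3}$.} Property (a) is \eqref{R3} with $M=\frac12$. Moreover,
\begin{align*}
P_K\wick{z^3}=3P_K\big(z\wick{z_{\le M}^2}\big)+P_K\big(\wick{z_{>M}^3}+3\wick{z_{>M}^2z_{\le M}}\big).
\end{align*}
So (b) holds with $V=3\wick{z_{\le M}^2}$, by \eqref{R1} and \eqref{R3}.

\case{The term $\wick{z^2}v_1$.} By \eqref{R2},
\begin{align}
\|P_K(\wick{z^2}P_{K'}v_1)\|_{X^{0,-b'}}\les R\max(K,K')^{\be+5\kk}(K')^{\frac12-s}.
\label{z2v}
\end{align}
We have $\be+5\kk+\frac12-s<0$ because $\be<\frac14$. The sum over all $K'$ therefore gives (a), and the sum over $K'>M$ is $\les RK^{\be+5\kk}M^{\be-1/2+\eta}$. The remaining part is
\begin{align*}
P_K\big(\wick{z^2}P_{\le M}v_1\big)=P_K(zV)+P_K\big(\wick{z_{>M}^2}P_{\le M}v_1\big),\qquad V=2z_{\le M}P_{\le M}v_1.
\end{align*}
Now (b) follows from \eqref{R1} and \eqref{R2}.

\case{The term $zv_1v_2$.} In $P_{K'}(v_1v_2)$, one factor has frequency $\ges K'$. Hence \eqref{str} with $p=4$ gives $\|P_{K'}(v_1v_2)\|_{L^2_{t,x}}\les(K')^{1/2-s}$. By \eqref{R1}, the norm $\|P_K(zP_{K'}(v_1v_2))\|_{L^2_{t,x}}$ is bounded by the right-hand side of \eqref{z2v}. Summing as before gives (a), and (b) with $V=P_{\le M}(v_1v_2)$.

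\case{The term $v_1v_2v_3$.} Apply \eqref{dualstr}, with a factor of frequency $\ges K$ in $L^{10/3}_{t,x}$ and the other two in $L^5_{t,x}$. As $s>\frac7{10}$, we get $\|P_K(v_1v_2v_3)\|_{X^{0,-b'}}\les K^{4/5-s}=K^{\be+\eta-1/5}$. This gives (a). By \eqref{KM}, it also gives (b) with $V=0$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:LWP}}

We work on the event of full probability where $R_J<\infty$ for all $J$ with rational endpoints, and we look for
\begin{align}
(v,\dt v)\in X^{s,b}\times X^{s-1,b}\quad\text{on every compact subinterval of }J_{\max}.
\label{class}
\end{align}
As $5\kk<\eta$, property (a) implies $\|F\|_{X^{s-1,-b'}}\les Y$. By Proposition \ref{PROP:adm}, the map sending $v$ to \eqref{wickcube} is a bounded polynomial map from $X^{s,b}$ to $X^{s-1,-b'}$, with bounds that are uniform over subintervals of $J$. By \eqref{duhamel}, the contraction principle solves the equation for $v$ from any initial time in $J$ and any data in $\HH^s$. The time of existence depends only on $R_J$ and the norm of the data. This gives a unique maximal solution.

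The series in Section \ref{SEC:tools} and in the proof of Proposition \ref{PROP:adm} converge absolutely. Hence the polynomial maps built from $z_{\le K}$ converge to the one built from $z$, uniformly on bounded sets. It follows that $u^K-z_{\le K}\to v$ in the class \eqref{class}. This completes the proof. \qed

\medskip

We record two consequences for $J\subset J_{\max}$. First, by the same convergence,
\begin{align}
\wick{(u_{\le K})^3}\longrightarrow\wick{u^3}\quad\text{in }X^{s-1,-b'}.
\label{conv}
\end{align}
Second, Proposition \ref{PROP:adm} and the Duhamel formula show that
\begin{align}
u=z+Z+w,\qquad Z:=-\I(\wick{z^3}),
\label{expansion}
\end{align}
where $Z$ is $2$-controlled with bound $CR$, and $w$ is $1$-controlled with some finite bound $Y$.

\section{Modified energy estimate}\label{SEC:energy}

Fix $q\in\Z^3$. From now on, constants may depend on $q$.

\subsection{Quartic estimates}

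Let $N_1\sim N_2$ and $N_1\ge N_2\ge N_3\ge N_4$, and write
\begin{align*}
L=N_1,\qquad\mu=N_3,\qquad\nu=N_4.
\end{align*}
Let $D_1,\dots,D_4$ be elementary. Let $u_j$ be $P_{N_j}D_j$ applied either to $z$, in which case we call $u_j$ \emph{Gaussian}, or to a controlled function. Set
\begin{align*}
\BB(t)=\int_{\T^3}e^{-iq\cdot x}\wick{u_1u_2u_3u_4}(t)\,dx,\qquad\TT(t)=\int_0^t\BB(t')\,dt',
\end{align*}
where the Wick ordering acts only on the Gaussian factors.

\begin{proposition}\label{PROP:quartic}
There is a random variable $Q\lep1$, depending on the $N_j$ and $D_j$ but not on the controlled functions, with the following property. If the controlled functions are $2$-controlled with bound $1$, then
\begin{align}
\sup_J|\BB|\le QL^{4\be-1+}.
\label{fixed}
\end{align}
Moreover,
\begin{align}
\sup_J|\TT|\le QL^{-c}\mu^{6\be-2},
\label{target}
\end{align}
provided that, when exactly one factor is controlled, it is $1$-controlled with bound $1$.
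\end{proposition}

\begin{proof}
Let $f$ be the Wick product of the Gaussian factors. We let $Q$ change from line to line.

Let $K$ be the largest frequency size of a controlled factor, with $K=1$ if there is none. We may replace $f$ by $P_{\les K}f$. If $K\ll L$, then $f$ has a factor of frequency size $L$, and Proposition \ref{PROP:sto}\,(i) gains $(K/L)^{3/2}$. We put the controlled factor of size $K$ in $L^\infty_tL^2_x$. We put the other controlled factors in $L^\infty_tL^6_x$, where each is $\les L^{\be+}$ by \eqref{w1} and Bernstein's inequality. Thus $|\BB|\le QL^{3\be+}(K/L)^{3/2}K^{\be-1}$, which proves \eqref{fixed}.

In proving \eqref{target}, we may now assume that $L$ is large. The following four cases are exhaustive.

\case{Case 1: at least two of $u_1,u_2,u_3$ are controlled.} Let $k\in\{2,3\}$ be their number. We put $f$ in $L^\infty_{t,x}$. If $u_4$ is controlled, we put it in $L^5_{t,x}$, where it is bounded, and set $p=\frac{5k}4$. If $u_4$ is Gaussian, we set $p=k$. The controlled factors among $u_1,u_2,u_3$ go in $L^p_{t,x}$, where they are $\les N_j^{\be-2/p+}$ by \eqref{str} and \eqref{w1}. Each Gaussian factor contributes $N_j^\be$, and $\nu\le\mu$. Hence $|\TT|\le QL^{a+}\mu^{d-a}$, where $d=3\be-\frac85$ or $d=4\be-2$, respectively. At least $k-1$ of $u_1,u_2$ are controlled, so
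\begin{align*}
a\le2\be-\tfrac{2(k-1)}p\le2\be-\tfrac45\le-\tfrac1{10}.
\end{align*}
As $\be\ge\frac16$, we also have $d\le6\be-2-\frac1{10}$. Therefore $|\TT|\le QL^{-1/10+}\mu^{6\be-2}$.

\case{Case 2: all factors are Gaussian.} The time integral produces a factor $O(\jb{\theta_1+\dots+\theta_4}^{-1})$. By \eqref{orth} and Lemma \ref{LEM:count}\,(ii),
\begin{align*}
\|\TT(t)\|_{L^2(\Omega)}\les\big((L^2\mu\nu)^{2\be-3}L^3\mu^2\nu^3\big)^{\frac12}\le L^{2\be-\frac32}\mu^{2\be-\frac12}\le L^{-2\be}\mu^{6\be-2}.
\end{align*}
We conclude by Lemma \ref{LEM:sup}.

\case{Case 3: $u_4$ and exactly one other factor are controlled.} Call the other factor $w_K$. Then $K\ge\mu$ and $f=\wick{z_Az_B}$, with $A\sim L$ and $A\geq B\ge\mu$. By \eqref{duality}, Proposition \ref{PROP:sto}\,(ii) and \eqref{w1},
\begin{align}
\begin{split}
|\TT|&\les\|P_{\les K}f\|_\M\|u_4\|_{X^{1/2,b}}\|w_K\|_{X^{0,b}}\le QL^{2\be-1+}\mu^{\be-\frac12}\nu^{\be-\frac12}\\
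&=Q\mu^{6\be-2}\cdot L^{\frac12-3\be+}(\mu/L)^{\frac32-5\be}\nu^{\be-\frac12}
\le Q\mu^{6\be-2}\cdot L^{0+}\Big(\frac{\mu}{L\nu}\Big)^{\frac14}.
\end{split}
\label{case3}
\end{align}
This suffices unless $\mu\ge L^{19/20}$ and $\nu\le L^{1/20}$, which we now assume. Decompose $w_K$ by \eqref{w2}, with $k=2$ and $M\sim L^{1/20}$. For the remainder $r$, the bound \eqref{case3} improves by $M^{2\be-1/2}$, which is enough.

In the other term, we expand $u_4$ and $V$ in spatial Fourier series. We have
\begin{align*}
\sup_J\sum_{p}|\widehat u_4(t,p)|\cdot\int_J\sum_{p'}|\widehat V(t',p')|\,dt'\les\nu^{\frac32}M^2\les L^{\frac7{40}}.
\end{align*}
So this term is at most $CL^{7/40}$ times the supremum, over $t,t'\in J$, $|p|\les\nu$ and $|p'|\les M$, of the modulus of
\begin{align*}
X=\int_{\T^3}e^{i(p-q)\cdot x}f(t)\,S(t-t')\big(e^{ip'\cdot x}z(t')\big)\,dx.
\end{align*}
The three Gaussian frequencies in $X$ have size $\ges\mu$, and their sum $q-p-p'$ is $O(L^{1/20})$. No two of them can cancel, so there are no contractions. There are $O(L^6)$ terms, each with coefficient $O(\mu^{3\be-11/2})$. Hence $\|X\|_{L^2(\Omega)}\les L^3\mu^{3\be-11/2}\le L^{3\be-9/4}$. By Lemma \ref{LEM:sup}, the contribution to $\TT$ is at most $QL^{3\be-2}\le QL^{-1/2}\mu^{6\be-2}$.

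\case{Case 4: exactly one factor is controlled.} Call it $w_K$. Then $f=\wick{z_{A_1}z_{A_2}z_{A_3}}$. By \eqref{duality}, Proposition \ref{PROP:sto}\,(iii) and \eqref{w1},
\begin{align}
|\TT|\le QL^{0+}\Bf K^{\be-1}=Q\mu^{6\be-2}\cdot L^{-2\be+}(\mu/L)^{\frac32-4\be}K^{\frac12}.
\label{case4}
\end{align}
This suffices if $K\les1$. It also suffices if $\mu\le L^{3/4}$, since the factor after the dot is then at most $L^{1/8-\be+}$. So assume that $K\gg1$ and $\mu\ge L^{3/4}$. Decompose $w_K$ by \eqref{w2}, with $k=1$ and $M\sim K^{3/5}$. For $r$, the bound \eqref{case4} improves by $M^{\be-1/2}$. This is enough, because
\begin{align}
L^{-2\be}K^{\frac12}M^{\be-\frac12}\les L^{\frac15-\frac{7\be}5}\le L^{-\frac1{30}}.
\label{gain}
\end{align}

By Fubini's theorem, the other term equals
\begin{align*}
\int_0^t\!\int_{\T^3}V(t')\,P_{\les M}\big(z(t')G(t',t)\big)\,dx\,dt',
\qquad
G(t',t):=\int_{t'}^tS^{\mathsf T}(t''-t')\big(e^{-iq\cdot x}f(t'')\big)\,dt'',
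\end{align*}
where $S^{\mathsf T}$ is the transpose of $S$. It is therefore
\begin{align}
\les M^{\be+}\sup_{t,t'\in J}\|P_{\les M}(z(t')G(t',t))\|_{L^2_x}.
\label{kernel}
\end{align}
This quantity does not involve the controlled function. By Lemma \ref{LEM:sup}, it is enough to estimate $P_{\les M}(zG)$ in $L^2(\Omega\times\T^3)$ at fixed times. With $n=n_1+n_2+n_3-q$, we have
\begin{align*}
G&=\sum a(\nn_1,\nn_2,\nn_3)\wick{\gf_{\nn_1}\gf_{\nn_2}\gf_{\nn_3}}e^{in\cdot x},\\
|a|&\les K^{-1}(A_1A_2A_3)^{\be-\frac32}\sum_\pm\jb{\theta_1+\theta_2+\theta_3\pm\jb n}^{-1},
\end{align*}
where the sum is over $\jb{n_j}\sim A_j$ and $|n|\sim K$. As in \eqref{window}, $\sum|a|^2\les K^{-2}\Bf^2$. The frequency $n_0$ of $z(t')$ satisfies $|n_0+n|\les M$, so $|n_0|\sim K$. We expand $zG$ by \eqref{contr}.

In the fully Wick ordered part, there are $O(M^3)$ choices of $n_0$ for each $n$. By \eqref{orth}, its norm is $\les M^{3/2}K^{\be-3/2}K^{-1}\Bf$. Its contribution to \eqref{kernel} is thus the bound \eqref{case4} multiplied by $M^\be(M/K)^{3/2}\les K^{-1/5}$. This is enough, by \eqref{KM} and \eqref{gain}.

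Consider a contraction. After relabelling, it has $\nn_1=-\nn_0$, and $A_2\ge A_3$. It vanishes unless $A_1\sim K$. Two of the four frequency sizes are at most $A_2$, so $A_2\ge\mu$. The vector $p=n_2+n_3-q$ satisfies $|p|\les M$, and $n=n_1+p$. We use \eqref{orth} in $(\nn_2,\nn_3)$, the Cauchy--Schwarz inequality in $\nn_1$, and Lemma \ref{LEM:count}\,(i) for the sum over $n_1$. The squared norm of the contraction is then
\begin{align*}
\les K^{2\be}\sum_{|n_2+n_3-q|\les M}|a|^2
\les K^{2\be-2}(KA_2A_3)^{2\be-3}A_3^3\sum_{|p|\les M}\frac{K^3}{\jb p}
\les K^{4\be-2}M^2\mu^{4\be-3}.
\end{align*}
Up to $QL^{0+}$, its contribution to \eqref{kernel} is
\begin{align*}
K^{2\be-1}M^{1+\be}\mu^{2\be-\frac32}
\sim\mu^{6\be-2}\cdot K^{\frac{13\be}5-\frac25}\mu^{\frac12-4\be}
\le\mu^{6\be-2}\cdot L^{-\frac1{40}-\frac{2\be}5}.
\end{align*}
Here we used $\be\ge\frac16$, $K\le L$ and $\mu\ge L^{3/4}$. This completes the proof.
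\end{proof}

When we insert \eqref{expansion} into $\TT$, only one type of term is not covered by \eqref{target}: three Gaussian factors and one factor $Z$. Such a term is close to its mean.

\begin{lemma}\label{LEM:fluct}
Suppose that three of the $u_j$ are Gaussian and that the remaining one comes from $Z$. Then $\sup_J|\TT-\E\TT|\lep L^{-c}\mu^{6\be-2}$.
\end{lemma}

\begin{proof}
The variable $\TT(t)$ lies in the Wiener chaoses of order at most $6$. Let $\zeta$ be as in \eqref{poincare}. It is $1$-controlled with bound $1$, since $\al>\frac65$. The derivative $\partial_\zeta\TT$ is a sum of four terms. In three of them a Gaussian factor is replaced by $\zeta$, so that there are two controlled factors, coming from $\zeta$ and $Z$. In the fourth, $Z$ is replaced by $\partial_\zeta Z=-3\I(\wick{z^2}\zeta)$, which is $1$-controlled with bound $CR$ by Proposition \ref{PROP:adm}. So \eqref{target} applies to all four terms, and
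\begin{align*}
\sup_\zeta|\partial_\zeta\TT(t)|\les RQL^{-c}\mu^{6\be-2}.
\end{align*}
We conclude by \eqref{poincare} and Lemma \ref{LEM:sup}, using \eqref{fixed} for the time derivative.
\end{proof}

\subsection{Concentration of the flux}

For $J\subset J_{\max}$, define
\begin{align*}
F_N(t)=-\int_0^t\!\int_{\T^3}e^{-iq\cdot x}\,\Pi_N\,dx\,dt'.
\end{align*}
This makes sense by \eqref{duality}. The function $\dt Iu$ has finitely many Fourier coefficients, each in $H^b(J)$, so the product rule leading to \eqref{balance} holds by density. In particular, $F_N(t)=E_N(t)-E_N(0)$ when $q=0$.

Let $F_N^K$ be the same expression with $u_{\le K}$ in place of $u$. By \eqref{conv}, $F_N^K\to F_N$ as $K\to\infty$. Insert \eqref{expansion} into $F_N^K$, and consider the part which is cubic in $z$ and linear in $Z$. This part is defined whether or not $J\subset J_{\max}$. Let $\Mf_N^K(t)$ be its expectation. If $q\ne0$, then $\Mf_N^K=0$, because the law of $z$ is translation invariant.

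\begin{proposition}\label{PROP:conc}
For large $N$, there are random variables $Q_N\lep N^{\g-c}$, not depending on $(\phi_0,\phi_1)$, such that whenever $J\subset J_{\max}$,
\begin{align*}
\sup_K\sup_J|F_N^K-\Mf_N^K|\le Q_N(1+Y)^4.
\end{align*}
Here $Y$ is the bound of $w$ in \eqref{expansion}.
\end{proposition}

\begin{proof}
Put $\rho(\xi)=m(\xi)m(q/N-\xi)$ and
\begin{align*}
m_j=m(n_j/N),\qquad\rho_j=\rho(n_j/N),\qquad c_j=m_1m_2m_3m_4-\rho_j.
\end{align*}
We have $\E[\dt\widehat z(t,n)\,\widehat z(t,n')]=0$ for all $n,n'$. So the factor $\dt Iu$ in $\Pi_N$ may be moved inside the Wick product. Symmetrising, we get
\begin{align}
\frac d{dt}F_N^K=\frac14\sum_{n_1+\dots+n_4=q}\ \sum_{j=1}^4c_j\,\dt^{(j)}\wick{\textstyle\prod_{i=1}^4\widehat{u_{\le K}}(t,n_i)},
\label{flux}
\end{align}
where $\dt^{(j)}$ differentiates the $j$th factor only.

Decompose each factor dyadically. By symmetry, it is enough to treat the blocks with $N_1\ge\dots\ge N_4$. If $L=N_1\ll N$, all the $c_j$ vanish. So $L\ges N$, and $N_2\sim L$ once $N$ is large. On such a block we write
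\begin{align}
\sum_{j=1}^4c_j\dt^{(j)}=c_1\dt+\sum_{j=2}^4(\rho_1-\rho_j)\jb{n_j}\cdot\jb{n_j}^{-1}\dt^{(j)}.
\label{split}
\end{align}

Say that a symbol has \emph{mass} $\les a$ if, on the support of the block, it equals $\int e^{i\sum_jy_j\cdot n_j}d\lambda(y)$ for a deterministic measure $\lambda$ of total variation $\les a$. Such a symbol acts as a superposition of translations of the four factors. By Fourier inversion, $m_j$, $\rho_j$ and $c_j$ have mass $\les1$, while $\jb{n_j}$ and the components of $n_j$ have mass $\les N_j$.

We claim that $(\rho_1-\rho_j)\jb{n_j}$ has mass $\les\min(\mu,N)$ for $j=2,3,4$. This symbol vanishes unless $N_j\les N$, which proves the claim for $j=3,4$. For $j=2$, we may assume $L\sim N$. As $\rho(\xi)=\rho(q/N-\xi)$,
\begin{align*}
\rho_2-\rho_1=\frac{n_3+n_4}N\cdot\int_0^1\nabla\rho\Big(\frac{n_1+\vartheta(n_3+n_4)}N\Big)\,d\vartheta.
\end{align*}
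This has mass $\les\mu/N$, and the claim follows.

Now integrate \eqref{split} in time and insert \eqref{expansion}. The first term vanishes unless $L\sim N$. It gives a superposition, of mass $\les1$, of terms $\BB(t)-\BB(0)$. These are bounded by \eqref{fixed}, and so are the expectations of those which enter $\Mf_N^K$. The other terms give superpositions, of mass $\les\min(\mu,N)$, of terms $\TT(t)$. We apply Lemma \ref{LEM:fluct} to those with three factors $z$ and one factor $Z$, and \eqref{target} to all the others. By Minkowski's inequality in $L^p(\Omega)$, for the superpositions and for the sum over the blocks, the proposition holds with
\begin{align*}
Q_N\lep N^{4\be-1+}+\sum_{L\ges N}\ \sum_{\nu\le\mu\le L}\min(\mu,N)\,\mu^{6\be-2}L^{-c}.
\end{align*}
Since $4\be-1<0\le\g=6\be-1<1$, we have $\min(\mu,N)\mu^{6\be-2}\le N^\g$, and the right-hand side is $\les N^{\g-c/2}$.
\end{proof}

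\section{The mean flux}\label{SEC:mean}

In this section $q=0$, so that $\rho_j=m_j^2$. Recall that $\theta_j=\iota_j\jb{n_j}$, and define
\begin{align}
\Theta=\sum_{j=1}^4\theta_j,\qquad
\Psi=\sum_{j=1}^4\iota_j\jb{n_j}^{2\al-1},\qquad
\Gamma=\sum_{j=1}^4c_j\theta_j=m_1m_2m_3m_4\,\Theta-\sum_{j=1}^4m_j^2\theta_j.
\label{symbols}
\end{align}

\subsection{An exact formula}

\begin{lemma}\label{LEM:formula}
As $K\to\infty$, $\Mf_N^K(t)$ converges to the absolutely convergent sum
\begin{align}
\Mf_N(t)=-\frac3{32}\sum_{\substack{\nn_1,\dots,\nn_4\\ n_1+\dots+n_4=0}}\frac{\Psi\,\Gamma}{\prod_j\jb{n_j}^{2\al}}\int_0^{|t|}(|t|-r)\cos(r\Theta)\,dr.
\label{mean}
\end{align}
A dyadic block with sizes $L\sim N_2\ge\mu\ge\nu$ contributes only if $L\ges N$, and its contribution is, uniformly on $J$,
\begin{align}
\les L^{1-2\al}(\mu\nu)^{3-2\al}\min(\mu,N).
\label{block}
\end{align}
\end{lemma}

\begin{proof}
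We have $\E[\widehat z(t,n)\widehat z(t',-n)]=\jb n^{-2\al}\cos((t-t')\jb n)$. For $n_1+\dots+n_4=0$, Wick's theorem gives
\begin{align*}
\E\big[\wick{\widehat z(n_1)\widehat z(n_2)\widehat z(n_3)}\,\widehat Z(n_4)\big](t)
=-6\int_0^t\prod_{j=1}^3\frac{\cos(r\jb{n_j})}{\jb{n_j}^{2\al}}\cdot\frac{\sin(r\jb{n_4})}{\jb{n_4}}\,dr.
\end{align*}
If $\dt^{(j)}$ is applied inside the expectation, the $j$th trigonometric factor is differentiated in $r$. The product of the four trigonometric factors is $\frac1{16i}\sum_\iota\iota_4e^{ir\Theta}$, and the differentiation multiplies each term by $i\theta_j$. The four positions of $Z$ cancel the factor $\frac14$ in \eqref{flux}. Hence
\begin{align*}
\frac d{dt}\Mf_N^K=-\frac6{16}\sum\frac{\iota_4\jb{n_4}^{2\al-1}\,\Gamma}{\prod_j\jb{n_j}^{2\al}}\int_0^te^{ir\Theta}\,dr,
\end{align*}
where the sum carries the symbol of $P_{\le K}$ in each variable. By symmetry, $\iota_4\jb{n_4}^{2\al-1}$ may be replaced by $\frac14\Psi$. Reversing all signs replaces $e^{ir\Theta}$ by $\cos(r\Theta)$. Integrating in time gives the truncated version of \eqref{mean}.

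It remains to prove \eqref{block} with absolute values inside the sum. The function $\theta\mapsto\operatorname{sgn}(\theta)|\theta|^{2\al-1}$ is odd, and $|\theta_1+\theta_2|\les|\Theta|+\mu$. So $|\Psi|\les L^{2\al-2}(\mu+|\Theta|)$. As in \eqref{split}, $|\Gamma|\les\mu+|\Theta|$. Also $|\Gamma|\les N$, since $c_j=0$ unless $|n_j|\les N$. The time integral is $O(\jb\Theta^{-2})$, and
\begin{align*}
|\Psi\,\Gamma|\jb\Theta^{-2}\les L^{2\al-2}\big(\mu\min(\mu,N)\jb\Theta^{-2}+1\big).
\end{align*}
The block has $O(L^3\mu^3\nu^3)$ terms, and $\sum\jb\Theta^{-2}\les L^3\mu^2\nu^3$ by Lemma \ref{LEM:count}\,(ii). Multiplying by $(L^2\mu\nu)^{-2\al}$ gives \eqref{block}. These bounds are summable for $\al>\frac54$.
\end{proof}

\subsection{The Kolmogorov--Zakharov constant}

\begin{proposition}\label{PROP:mean}
As $N\to\infty$, we have $N^{-\g}\Mf_N(t)\to-\ep_*|t|$ uniformly on $J$.
\end{proposition}

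\begin{proof}
For $\al=\frac43$, the sum of \eqref{block} over all blocks is $O(1)$. For $\al>\frac43$, each term is smaller by a factor $O(N^{8/3-2\al})$, so $\Mf_N\to0$. From now on, let $\al\le\frac43$, so that $2\al=3-2\be$.

\case{Step 1: reduction to one block.} Write $N_j=\lambda_jN$ with $\lambda_j\in2^\Z$. After division by $N^\g$, the bound \eqref{block} becomes
\begin{align}
\lambda_1^{2\be-2}(\lambda_3\lambda_4)^{2\be}\min(\lambda_3,1),\qquad\lambda_1\sim\lambda_2\ges1,\quad\lambda_2\ge\lambda_3\ge\lambda_4.
\label{dom}
\end{align}
This is summable and does not depend on $N$. By dominated convergence, we may compute the limit for fixed $\lambda_1,\dots,\lambda_4$ and then sum.

\case{Step 2: the limit of one block.} The function $\Psi\Gamma\prod_j\jb{n_j}^{-2\al}$ has order $-6\al$, and $\g=9-6\al-1$. With $r=y/N$, the contribution of the block to $N^{-\g}\Mf_N(t)$ is therefore
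\begin{align}
-\frac3{32}\int_0^{N|t|}\Big(|t|-\frac yN\Big)G_N(y)\,dy,\qquad
G_N(y)=N^{-9}\sum a_{N,\iota}\Big(\frac{n_1}N,\dots,\frac{n_4}N\Big)\cos\Big(\frac{y\Theta}N\Big).
\label{oneblock}
\end{align}
Here $a_{N,\iota}$ is $N^{6\al}\Psi\Gamma\prod_j\jb{n_j}^{-2\al}$ times the Littlewood--Paley cutoffs. It is a sum of boundedly many products $\prod_j\chi_j(n_j/N)$, with the $\chi_j$ bounded in $C_c^\infty(\R^3\setminus\{0\})$. For such a product,
\begin{align*}
\sum_{n_1+\dots+n_4=0}\ \prod_j\chi_j(n_j/N)e^{ir\theta_j}=\int_{\T^3}\prod_jf_j\,dx,\qquad f_j(x)=\sum_n\chi_j(n/N)e^{i(n\cdot x+\iota_jr\jb n)}.
\end{align*}
Put two factors in $L^2$ and estimate the other two by \eqref{disp}. This gives $|G_N(y)|\les\jb y^{-2}$ on the range of integration. For fixed $y$, the sum $G_N(y)$ is a Riemann sum, which converges to
\begin{align*}
G(y)=\sum_\iota\int_{\xi_1+\dots+\xi_4=0}a_\iota(\xi)\cos\Big(y\sum_j\iota_j|\xi_j|\Big)\,d\xi_1d\xi_2d\xi_3.
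\end{align*}
The symbol $a_\iota=\lim_Na_{N,\iota}$ is obtained by replacing $\jb{n_j}/N$ by $r_j=|\xi_j|$, and it depends only on $r_1,\dots,r_4$. By dominated convergence, \eqref{oneblock} tends to $-\frac3{32}|t|\int_0^\infty G\,dy$, uniformly on $J$.

Take $p=\xi_1+\xi_2$ as a variable, apply \eqref{bipolar} to $\xi_1$ and to $\xi_3$, and use $dp=4\pi|p|^2d|p|$. The image of $d\xi_1d\xi_2d\xi_3$ in the variables $r_j$ is $16\pi^3r_1r_2r_3r_4\,\ell(r)\,dr$, where
\begin{align*}
\ell(r)=\big(\min(r_1+r_2,r_3+r_4)-\max(|r_1-r_2|,|r_3-r_4|)\big)_+.
\end{align*}
The function $\ell$ is continuous, and it is symmetric because the measure is. Thus $G$ is the cosine transform of a continuous compactly supported function of $\sum_j\iota_jr_j$. As $G$ is integrable, Fourier inversion gives
\begin{align*}
\int_0^\infty G\,dy=16\pi^4\sum_\iota\int_{\R_+^4}\delta\Big(\sum_j\iota_jr_j\Big)a_\iota\,r_1r_2r_3r_4\,\ell(r)\,dr.
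\end{align*}
If all signs agree, the integral vanishes. If $r_1=r_2+r_3+r_4$, then $\ell=0$. So only the six patterns with two signs of each kind remain, and they contribute equally. If $r_1+r_2=r_3+r_4$, then $\ell=2\min_jr_j$.

\case{Step 3: summation and scaling.} For a function $f$ on $\R_+$, write
\begin{align*}
[f]=f(r_1)+f(r_2)-f(r_3)-f(r_4).
\end{align*}
On the resonant set, the symbols $\Psi$ and $\Gamma$ of \eqref{symbols} become $[r^{2\al-1}]$ and $-[rm^2]$. We sum over the blocks and use $\frac3{32}\cdot16\cdot6\cdot2=18$. This gives
\begin{align}
\lim_{N\to\infty}N^{-\g}\Mf_N(t)=18\pi^4|t|\int_{\R_+^4}\delta([r])\,\frac{\min_jr_j}{(r_1r_2r_3r_4)^{2\al-1}}\,[r^{2\al-1}]\,[rm^2]\,dr.
\label{collision}
\end{align}
This is the collision integral of the wave kinetic equation at the spectrum $|\xi|^{1-2\al}$, tested against $|\xi|m(\xi)^2$.

The integral converges absolutely. Indeed, consider a region where the $r_j$, in decreasing order, have sizes $\lambda_1\sim\lambda_2\ge\lambda_3\ge\lambda_4$. Its measure for $\delta([r])\,dr$ is $\les\lambda_1\lambda_3\lambda_4$. On it, $|[r^{2\al-1}]|\les\lambda_1^{2\al-2}\lambda_3$ and $|[rm^2]|\les\min(\lambda_3,1)$, and $[rm^2]=0$ if $\lambda_1\ll1$. So the region contributes at most a multiple of \eqref{dom}.

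We finish with the scaling computation familiar from the theory of KZ spectra \cite{ZLF}. Put
\begin{align*}
(r_1,r_2,r_3,r_4)=\varrho\,(a,1-a,a',1-a'),\qquad\delta([r])\,dr=\varrho^2\,d\varrho\,da\,da'.
\end{align*}
Let $(y_1,\dots,y_4)=(a,1-a,a',1-a')$ and $\iota=(1,1,-1,-1)$. The integral in \eqref{collision} becomes
\begin{align*}
\int_0^1\!\!\int_0^1\frac{\min_jy_j}{(y_1y_2y_3y_4)^{2\al-1}}\big(\Phi(a)-\Phi(a')\big)
\bigg(\int_0^\infty\varrho^{\g-1}\sum_j\iota_jy_j\,m(\varrho y_j)^2\,d\varrho\bigg)da\,da'.
\end{align*}
If $\g>0$, the inner integral equals $c_m\g^{-1}\sum_j\iota_jy_j^{1-\g}=-c_m(H(a)-H(a'))$. If $\g=0$, we use $\sum_j\iota_jy_j=0$ and Frullani's formula
\begin{align*}
\int_0^\infty\big(m(\varrho y)^2-m(\varrho)^2\big)\frac{d\varrho}\varrho=-\log y.
\end{align*}
The inner integral is then $-(H(a)-H(a'))$, whatever $m$ is. Finally, the integrand is invariant under $a\mapsto1-a$ and under $a'\mapsto1-a'$. Hence the right-hand side of \eqref{collision} is $-\ep_*|t|$. By Fubini's theorem, this also shows that \eqref{eps} is finite.
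\end{proof}

\subsection{Proof of Theorems \ref{THM:main} and \ref{THM:local}}

Fix $q\in\Z^3$ and an interval $J\ni0$ with rational endpoints. By Proposition \ref{PROP:conc}, $\sum_N\E[N^{-\g}Q_N]<\infty$, where $N$ runs over the large dyadic numbers. So $N^{-\g}Q_N\to0$ almost surely. We intersect these countably many events with the event of Proposition \ref{PROP:LWP}. The result has full probability and does not depend on $(\phi_0,\phi_1)$.

On this event, take any $(\phi_0,\phi_1)\in\HH^{6/5}$. Every compact subset of $J_{\max}$ lies in some such $J\subset J_{\max}$, on which the bound $Y$ of $w$ is finite. We let $K\to\infty$ in Proposition \ref{PROP:conc}, using Lemma \ref{LEM:formula}, and then let $N\to\infty$. This gives
\begin{align*}
N^{-\g}\sup_J\big|F_N-\mathbf 1_{q=0}\,\Mf_N\big|\longrightarrow0.
\end{align*}
By Proposition \ref{PROP:mean}, $N^{-\g}F_N(t)\to-\mathbf 1_{q=0}\,\ep_*|t|$ uniformly on $J$. This is Theorem \ref{THM:local} for $\varphi=e^{-iq\cdot x}$, and the general case follows by linearity. For $q=0$ we have $F_N(t)=E_N(t)-E_N(0)$, which gives Theorem \ref{THM:main}. \qed

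\end{document}
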